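\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\tV}{\widetilde{V}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title{Flows of finite Rohlin dimension on classifiable C$^*$-algebras and the generic flow on the Jiang--Su algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
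\maketitle

\begin{abstract}
Let $A$ be a unital separable simple nuclear $\cZ$-stable C$^*$-algebra which satisfies the UCT and has a tracial state. We show that the flows on $A$ of finite Rohlin dimension are classified, up to cocycle conjugacy, by the induced flow on the traces and a rotation map $K_1(A)\to H^1(\R,\Aff T(A))$. Every value of this invariant occurs, and these flows form a dense $G_\delta$ set among all flows on $A$. In particular the Jiang--Su algebra and every UHF algebra, which admit no Rohlin flow, have a comeagre cocycle conjugacy class of flows. We also show that finite Rohlin dimension is equivalent to a weak Rohlin property.
\end{abstract}

\section{Introduction}
Connes' classification of automorphisms of the injective II$_1$ factor \cite{Con} now has a counterpart for flows. Masuda and Tomatsu classified Rohlin flows on von Neumann algebras \cite{MT}, and Houdayer and Marrakchi proved that every outer flow with full Connes spectrum on the injective II$_1$ factor is a Rohlin flow \cite{HM}. For C$^*$-algebras the Rohlin property of flows was introduced by Kishimoto \cite{Kis}. Szab\'o classified Rohlin flows on nuclear $\mathcal O_\infty$-stable algebras and on classifiable $KK$-contractible algebras, and asked how far this extends to finite unital algebras \cite{Sz}. There the Rohlin property itself is an obstacle. It requires a large $K_1$-group, so that no AF algebra has a Rohlin flow, and neither has the Jiang--Su algebra $\cZ$. Finite Rohlin dimension, introduced for flows by Hirshberg, Szab\'o, Winter, and Wu \cite{HSWW}, is a weaker condition which is free of this obstruction.

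For automorphisms of $\cZ$, Sato overcame a similar obstacle by combining a weak Rohlin property with the Evans--Kishimoto intertwining argument \cite{Sat1}, \cite{EvK}. In \cite{Sat2} he obtained the weak Rohlin property on nuclear C$^*$-algebras by lifting central sequences from the weak closure. Here we carry out the corresponding programme for flows. The main result, Theorem \ref{main}, classifies the flows of finite Rohlin dimension on all finite unital classifiable C$^*$-algebras, with no restriction on $K$-theory or traces, and determines the range of the invariant. It applies to the generic flow, and to every flow after tensoring with one fixed flow on $\cZ$ (Corollary \ref{cor}). The invariant refines the rotation map of Connes and Kishimoto \cite{Con2}, \cite{Kis2}. A role for determinants in the classification of actions was also predicted by Gabe and Miller \cite{GM}.

In Section \ref{S2} we pass from finite Rohlin dimension to a weak Rohlin property, and from there to two commuting towers. Thus the sphere $S^3$ with its Hopf flow takes the place of Kishimoto's circle. Cocycles must then be straightened along all Hopf circles simultaneously, so we need a version of Lin's basic homotopy lemma \cite{Lin} for families of unitaries with no modulus of continuity. This is proved in Section \ref{S3} by the trace-kernel method of \cite{Sch}, \cite{CGSTW}. In Section \ref{S4} we prove the main theorem.

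We end this section with some notation. We call $A$ {\it classifiable} if it is unital, separable, simple, nuclear, $\cZ$-stable, satisfies the UCT, and $T(A)\ne\emptyset$. Put $\Aff(A)=\Aff T(A)$ and $U_\infty(A)=\bigcup_kU(M_k(A))$. For $h\in M_k(A)_{\rm sa}$ set $\hat h(\tau)=(\tau\otimes{\rm Tr})(h)$, and for $\sigma\in\Aut(A)$ set $\hat\sigma(\hat h)=\widehat{\sigma(h)}$. For a path $u$ in $U(M_k(A))$, let $\Delta(u)\in\Aff(A)$ be the de la Harpe--Skandalis determinant \cite{HS}, normalized so that $(e^{2\pi ith})_{0\le t\le1}$ has determinant $\hat h$. It is invariant under homotopies fixing the endpoints, and additive for concatenation and for pointwise products. If two paths in $U(M_k(A))$ are uniformly within $\eta<1$, their determinants differ by at most $k\eta$, whatever their lengths.

We put $A_\infty=\ell^\infty(A)/c_0(A)$ and $A^\infty=A_\infty/J_A$, where $J_A$ consists of the $(x_n)_n$ with $\max_{\tau\in T(A)}\tau(x_n^*x_n)\to0$. A limit trace is a trace $(x_n)_n\mapsto\lim_{n\to\omega}\tau_n(x_n)$, with $\tau_n\in T(A)$ and $\omega$ a free ultrafilter. Order zero maps are completely positive and contractive. For a flow $\alpha$, an $\alpha$-cocycle is a norm continuous map $w:\R\to U(A)$ with $w_{s+t}=w_s\alpha_s(w_t)$. A flow is cocycle conjugate to $\alpha$ if it is conjugate to $\Ad w_t\circ\alpha_t$ for some such $w$. The flows on a separable $A$ form a Polish space for pointwise norm convergence, uniform in $t\in[0,1]$, or equivalently on compact sets.

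\section{Central sequences}\label{S2}
Let $\alpha$ be a flow on a unital separable C$^*$-algebra $A$. Let $A_{\infty,\alpha}\subset A_\infty$ consist of the $(x_n)_n$ for which the maps $t\mapsto\alpha_t(x_n)$ are equicontinuous, and put $F=A_{\infty,\alpha}\cap A'$. We say that $x\in F$ has {\it frequency} $p$ if $\alpha_t(x)=e^{ipt}x$, and we write $F^\alpha$ for the fixed point algebra. By equicontinuity, estimates in $A_{\infty,\alpha}$ hold for far coordinates uniformly on compact sets of $t$. So the usual diagonal arguments are available.

\begin{definition}
The flow $\alpha$ has {\it Rohlin dimension at most $d$} \cite{HSWW} if for every $p>0$ there are normal elements $x_0,\dots,x_d\in F$ of frequency $p$ with $\sum_jx_j^*x_j=1$. We call these elements towers. The case $d=0$ is the Rohlin property.

Following the idea of \cite{Sat1}, we say that $\alpha$ has the {\it weak Rohlin property} if for every $p>0$ and $M\in\N$ there are a normal contraction $x\in F$ of frequency $p$ and $s\in F^\alpha$ such that
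\[s^*s=1-|x|,\qquad |x|s=s,\qquad s^*x^ks=0\quad(1\le k\le M).\]
\end{definition}

Suppose that $x_0,\dots,x_d$ are towers of frequency $2\pi/T$. Each $x_j$ defines a homomorphism $\pi_j:f\otimes a\mapsto f(x_j)a$ on the continuous $A$-valued functions on the closed disc which vanish at $0$. Write the points of the disc as $re^{-2\pi i\theta/T}$. Let $g_0(\theta)=\cos(\pi\theta/T)$ on $[-T/2,T/2]$ and $g_1(\theta)=\sin(\pi\theta/T)$ on $[0,T]$. For $i=(j,k)$, with $\theta$ in the domain of $g_k$, put
\[\Lambda_i(b)=\pi_j\big(r\,g_k(\theta)\,\alpha_\theta(b)\big)\quad(b\in A),\qquad h_i=\Lambda_i(1).\]
These are $m=2d+2$ order zero maps, which we number $i=1,\dots,m$. With maxima over $|\theta|\le T$, the definition gives
\begin{equation}\label{Lam}
\begin{gathered}
\textstyle\sum_ih_i^2=1,\qquad \Lambda_i(a)\Lambda_i(b)=h_i\Lambda_i(ab),\\
\|\alpha_t(\Lambda_i(b))-\Lambda_i(b)\|\le2\pi|t|\,\|b\|/T,\qquad
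\|\Lambda_i(b)-h_ib\|\le\max\|\alpha_\theta(b)-b\|,\\
\|a\Lambda_i(b)\|\le\max\|\alpha_\theta(a)b\|,\qquad
\|[a,\Lambda_i(b)]\|\le\max\|[\alpha_\theta(a),b]\|.
\end{gathered}
\end{equation}

The next lemma merges the towers into a single tower which is large in trace. Its last step is a familiar geometric series argument, cf.\ \cite{KR}.

\begin{lemma}\label{large}
Let $A$ be unital, separable, and $\cZ$-stable with $T(A)\neq\emptyset$, and let $\alpha$ have finite Rohlin dimension. Let $p>0$ and $L\in\N$. Give $C(\T)$ the flow for which the generator $z$ has frequency $p$, and give $M_L$ and $\cZ$ the trivial flow. Then there is an equivariant order zero map $\varphi:C(\T)\otimes M_L\to F$ with $1-\varphi(1)\in J_A$.
\end{lemma}
\begin{proof}
Let $D\subset A_\infty$ be a separable C$^*$-subalgebra containing $A$, and let $\tau$ range over the limit traces. We first claim that there are
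\begin{itemize}
\item[(a)] equivariant order zero maps $\varphi_1,\dots,\varphi_m:C(\T)\otimes\cZ\to F\cap D'$ with $\sum_i\varphi_i(1)=1$;
\item[(b)] $a=a^*\in F^\alpha\cap D'$ with $\|a\|\le2m$, $\tau(ya)=0$, and $\tau(ya^2)=\tau(y)$ for $y\in D$.
\end{itemize}
By a diagonal argument it suffices to satisfy these conditions approximately, with a finite subset of $A$ in place of $D$. Take a large $T\in(2\pi/p)\N$ and a unital embedding $\kappa:\cZ\to A$ which is sufficiently central. The maps
$f\otimes b\mapsto\pi_j(r^2g_k(\theta)^2f(e^{-ip\theta})\alpha_\theta(\kappa(b)))$
give (a), since they are equivariant up to $O(|t|/T)$.

For (b), note that $\Lambda_i(b)$ is a limit of sums $\sum_lf_l\alpha_{\theta_l}(b)$ with $f_l\in C^*(x_j)_+$, $\sum_l f_l\le1$, and $|\theta_l|\le T$. If $w\in C^*(x_0,\dots,x_d)_+$, then $\tau(wf_l\,\cdot)$ is a positive tracial functional on $A$. Hence
\[|\tau(yw\Lambda_i(b))|\le\|w\|\sup\{|\tau'(y\alpha_\theta(b))|:\tau'\in T(A),\ |\theta|\le T\},\qquad y,b\in A.\]
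Since $\cZ$ has a unique trace $\tau_\cZ$, we obtain the following. For fixed $Y\in C^*(A,x_0,\dots,x_d)$ and $b\in\ker\tau_\cZ$, the number $\sup_\tau|\tau(Y\Lambda_i(\kappa(b)))|$ is as small as we like when $\kappa$ is sufficiently central. Now take $b\in\cZ_{\rm sa}$ with $\|b\|\le2$, $\tau_\cZ(b)=0$, and $\tau_\cZ(b^2)=1$. Choose $\kappa_1,\dots,\kappa_m$ successively, applying this observation to $b$ and $b^2-1$, and put $a=\sum_i\Lambda_i(\kappa_i(b))$. Then $\tau(ya)$ and the cross terms of $\tau(ya^2)$ are small, and the diagonal terms are close to $\tau(yh_i^2)$. With (\ref{Lam}) this proves (b).

For $y\in D_+$, (b) gives $\tau(ya_\pm)=\tau(y|a|)/2\ge\tau(y)/4m$. Apply (b) $m$ times, enlarging $D$ each time, and take products of the elements $a_\pm/2m$. We get orthogonal positive contractions $q_1,\dots,q_m\in F^\alpha\cap D'$ with $\tau(yq_i)\ge c\tau(y)$, where $c=(8m^2)^{-m}$. Do this after adding the ranges of the $\varphi_i$ to $D$. Then $\psi=\sum_iq_i\varphi_i$ is an equivariant order zero map which commutes with the original $D$, and $\tau(y\psi(1))\ge c\tau(y)$ for $y\in D_+$.

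Write $\cZ=\cZ\otimes\cZ$, and let $\pi$ be the homomorphism on $C_0((0,1],\cZ)\otimes C(\T)\otimes\cZ$ associated with $\psi$. Take $h\in\cZ_+$ whose spectral measure is Lebesgue measure on $[0,1]$, and put $f_n(t)=\min\{1,n(t-h)_+\}$. Take order zero maps $\chi_n:M_L\to\cZ$ with $\tau_\cZ(\chi_n(1))\to1$. Uniformly in $t$, the element $f_n(t)\otimes\chi_n(1)$ and its square have traces tending to $t$. A diagonal argument applied to $f\otimes e\mapsto\pi(f_n\otimes f\otimes\chi_n(e))$ therefore gives an equivariant order zero map $\rho:C(\T)\otimes M_L\to F\cap D'$ with
\[\rho(1)-\rho(1)^2\in J_A,\qquad\tau(y\rho(1))\ge c\tau(y)\quad(y\in D_+).\]

Finally, let $\varphi:C(\T)\otimes M_L\to F$ be any equivariant order zero map such that $\varphi(1)$ is a projection modulo $J_A$. Take $\rho$ for a $D$ containing the range of $\varphi$. Using the functional calculus of order zero maps, set $\varphi'=(2\varphi-1)_++(1-2\varphi(1))_+\rho$. The summands have orthogonal ranges, so $\varphi'$ has order zero. Moreover $1-\varphi'(1)=(1-\varphi(1))(1-\rho(1))$ modulo $J_A$. Thus $\varphi'(1)$ is a projection modulo $J_A$ and $\tau(1-\varphi'(1))\le(1-c)\tau(1-\varphi(1))$. Iteration and a diagonal argument finish the proof.
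\end{proof}

\begin{theorem}\label{towers}
Let $A$ be unital, separable, simple, nuclear, and $\cZ$-stable with $T(A)\ne\emptyset$. For a flow $\alpha$ on $A$ the following are equivalent.
\begin{itemize}
\item[\rm(i)] $\alpha$ has finite Rohlin dimension.
\item[\rm(ii)] $\alpha$ has the weak Rohlin property.
\item[\rm(iii)] For every $p>0$ there are commuting normal $x_0,x_1\in F$ of frequency $p$ with $x_0^*x_0+x_1^*x_1=1$.
\end{itemize}
\end{theorem}
\begin{proof}
Clearly (iii) implies (i).

(i)$\Rightarrow$(ii). Take $L>M$ and $\varphi:C(\T)\otimes M_L\otimes M_m\to F$ from Lemma \ref{large}. Put $e=1-\varphi(1)$ and $f_i=\varphi(1\otimes e_{11}\otimes e_{ii})$. By \cite{MS}, $A$ has property (SI). This says that if $e,f\in A_\infty\cap A'$ are positive contractions, $e\in J_A$, and $\tau(f^k)$ is bounded away from $0$ over all $k$ and all limit traces, then $s^*s=e$ and $fs=s$ for some $s\in A_\infty\cap A'$. So there are central sequences of contractions $s_i=(s_{i,n})_n$ with $s_i^*s_i=e$ and $f_is_i=s_i$.

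Fix $T$ and put $s^{(n)}=\sum_i\Lambda_i(s_{i,n})$. Since $e$ and $f_i$ are invariant, (\ref{Lam}) gives
\[\|(1-f_{i,n})\Lambda_i(s_{i,n})\|\to0,\qquad\|\Lambda_i(s_{i,n})^*\Lambda_i(s_{i,n})-h_i^2e_n\|\to0.\]
The $f_i$ are orthogonal, so $\|s^{(n)*}s^{(n)}-e_n\|\to0$. Also $s^{(n)}$ commutes with $A$ asymptotically, and it is invariant up to $2\pi m|t|/T$. Letting $T\to\infty$ and diagonalizing, we get $s\in F^\alpha$ with $s^*s=e$ and $\varphi(1\otimes e_{11}\otimes1)s=s$. If $w\in M_L$ is the cyclic shift, then $s$ and $x=\varphi(z\otimes w\otimes1)$ are as required.

(ii)$\Rightarrow$(iii). We use a variant of Berg's technique \cite{Ber}. Let $N\in\N$ and $M=N^2+2N$. Take $x$ of frequency $p/N$ and $s$ as in (ii), with $s^*x^ks=0$ for $1\le k\le2M$. Represent $F$ faithfully on a Hilbert space. Write $x=Wr$, where $r=|x|$ and $W$ is a unitary Borel function of $x$. Let $s=v_0(1-r)^{1/2}$ be the polar decomposition, and put
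\[v_k=W^kv_0\quad(|k|\le M),\qquad v_\circ=P=1_{[0,1)}(r),\qquad P_0=1_{[0,1/2]}(r).\]
Since $rv_k=v_k$ for $|k|\le M$, the partial isometries $v_\circ$ and $v_k$ have initial projection $P$ and orthogonal ranges. If $f\in C_0([0,1))$, then $v_kf(r)$ belongs to $F$ and has frequency $kp/N$, and $v_\circ f(r)=f(r)\in F^\alpha$. If $f\in C_0((0,1])$, then $W^Nf(r)$ belongs to $F$ and has frequency $p$.

Choose $\chi:\Z\to[0,1]$ with $\chi(k)=1$ for $|k|\le N$, $\chi(k)=0$ for $|k|\ge N^2+N$, and $|\chi(k+1)-\chi(k)|\le N^{-2}$. Put $\chi(\circ)=1$ and $\vartheta(t)=\frac\pi2(1-|2t-1|)$. Summing over all indices including $\circ$, define
\begin{align*}
C&=1+\sum v_k\big(\cos(\chi(k)\vartheta(r))-1\big)v_k^*,\qquad
Y=\sum v_k\sin(\chi(k)\vartheta(r))W^Nv_k^*,\\
W_1&=W(1-P_0-v_{-1}P_0v_{-1}^*)+P_0v_{-1}^*+v_0P_0,\qquad X=CW_1^N.
\end{align*}
Then $Y\in F$ is normal, has frequency $p$, commutes with $C$, and $C^2+Y^*Y=1$. The unitary $W_1$ shifts the ranges of the $v_k$ as $W$ does, except that over $P_0$ it inserts the index $\circ$ between $-1$ and $0$. As $\chi(-1)=\chi(\circ)=\chi(0)$, both $\|[W_1,C]\|$ and $\|[W_1,Y]\|$ are at most $2N^{-2}$. Hence $X$ and $Y$ satisfy the algebraic relations in (iii) up to $O(1/N)$.

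The functions $c_0=1_{[0,1/2]}\cos\vartheta$ and $c_1=1_{[1/2,1]}\cos\vartheta$ are continuous. Computing $W_1^N$ gives
\begin{align*}
X&=c_1(r)W^N+\sum_{|k|\le N^2+N}v_k\big(\cos(\chi(k)\vartheta(r))-1\big)v_{k-N}^*\\
&\qquad-\sum_{k=-N}^{-1}v_{k+N}c_0(r)v_k^*+c_0(r)v_{-N}^*+X',\\
X'&=\sum_{k=-N+1}^{-1}v_{k+N-1}c_0(r)v_k^*+v_{N-1}c_0(r).
\end{align*}
Every term lies in $F$. The element $X-X'$ has frequency $p$, and $X'$ is a contraction of frequency $p-p/N$. So $\|\alpha_t(X)-e^{ipt}X\|\le p|t|/N$. Let $N\to\infty$ and diagonalize.
\end{proof}

\section{Homotopies and determinants}\label{S3}
In this section $A$ is classifiable. Let $Y$ be the cone over a compact metrizable space, with vertex $o$; an example is $Y=[0,T]$ with $o=0$. Put
\[B=C(Y,A)\supset A,\qquad V=\{f\in C(Y,\Aff(A)):f(o)=0\},\qquad \tV=\Big(\prod_nV\Big)\Big/c_0(V).\]
The product contains all sequences, bounded or not. For a unitary $u\in M_k(B)$, let $\Delta u(y)$ be the determinant of $u$ along any path from $o$ to $y$. Then $\Delta u\in V$. Applied to representing sequences, this defines a homomorphism $\Delta:U_\infty(B_\infty)\to\tV$. For a homomorphism $\varphi:C\to B_\infty$, let $\varphi_o:C\to A_\infty$ be its value at $o$. If unital homomorphisms $\varphi,\psi$ agree on limit traces, then $\Delta\varphi-\Delta\psi$ vanishes on exponentials, so it is defined on $K_1(C)$.

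We use the following known results. A homomorphism is {\it full} if the image of every nonzero element generates the codomain as an ideal.
\begin{itemize}
\item[(F1)] If $a,b\in M_k(B)_+$ and $d_\tau(a)<d_\tau(b)$ for all $\tau\in T(B)$, then $a\precsim b$. Indeed, $b$ is then full, and $B$ is exact and $\cZ$-stable \cite{Ror}. Hence a positive element of $B_\infty$ is full if and only if its limit traces are bounded away from $0$.
\item[(F2)] \cite{CETW} Let $D$ be unital, separable, nuclear, and $\cZ$-stable with $T(D)\neq\emptyset$, and let $C$ be separable and nuclear. Every continuous affine map $T(D^\infty)\to T(C)$ is induced by a homomorphism $C\to D^\infty$, which is unique up to unitary equivalence. The convex hull of the limit traces is dense in $T(D^\infty)$. Every unitary in the relative commutant of a separable self-adjoint subset of $D^\infty$ is an exponential in that commutant. In particular $K_1(D^\infty)=0$ and, taking $C=\mathbb C^2$, $K_0(D^\infty)=\ell^\infty(\Aff(D))/c_0$.
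\item[(F3)] \cite{ElK}, \cite[Section 5]{CGSTW} Let $C$ be separable and nuclear, and let $I$ be separable, stable, and $\cZ$-stable. A homomorphism from $C$ to $M(I)$ or $M(I)/I$ is absorbing if its forced unitization is full. An absorbing homomorphism to $M(I)/I$ with trivial Ext class lifts to $M(I)$. If $\psi:C\to M(I)$ is absorbing, every element of $KK(C,I)$ is the class of a Cuntz pair $(\varphi,\psi)$. If $(\varphi,\psi)$ is a Cuntz pair of absorbing maps with class $0$, then $\varphi\otimes1_\cZ$ and $\psi\otimes1_\cZ$ are approximately unitarily equivalent by unitaries in $1+I\otimes\cZ$.
\end{itemize}
For nonseparable $J$, the group $KK(C,J)$ is the inductive limit over separable subalgebras, and the UCT remains valid \cite[Appendix B]{CGSTW}. The classification of embeddings in \cite{CGSTW} is stated for simple codomains, so we adapt its proof to $B$.

\begin{lemma}\label{fam}
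Let $C$ be a unital separable nuclear C$^*$-algebra satisfying the UCT, and let $\psi:C\to B_\infty$ be unital and full.
\begin{itemize}
\item[\rm(i)] Suppose that a unital $\varphi:C\to B_\infty$ agrees with $\psi$ at $o$ and on limit traces, and $\Delta\varphi=\Delta\psi$. Then $\varphi=\Ad z\circ\psi$ for some $z\in U(B_\infty)$ with $z(o)=1$.
\item[\rm(ii)] For $\lambda\in\Hom(K_1(C),\tV)$ there is a unital $\varphi:C\to B_\infty$ which agrees with $\psi$ at $o$ and on limit traces, such that $\Delta\varphi-\Delta\psi=\lambda$.
\item[\rm(iii)] Let $Y=[0,T]$. Let $(\theta_t)_{t\in Y}$ be a pointwise continuous path of unital order automorphisms of $\Aff(A)$ which fix the image of $K_0(A)$ pointwise, with $\theta_0=\id$. Then there is a unital $\varphi:A\to B_\infty$ such that $\varphi_o$ is the inclusion and, for $a\in A_{\rm sa}$, the trace of $\varphi(a)$ is the constant sequence given by $t\mapsto\theta_t(\hat a)$.
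\end{itemize}
\end{lemma}
\begin{proof}
Let $J$, $B_\infty^0$, and $Q$ be the kernels of evaluation at $o$ on $J_B$, $B_\infty$, and $B^\infty$. Evaluation splits, so $0\to J\to B_\infty^0\to Q\to0$ is exact. We call a unitary {\it based} if its value at $o$ is $1$. Conjugation by unitaries changes neither traces nor $\Delta$.

Let $x\in J_+$ and $\varepsilon>0$. By (F1), applied to coordinates, there is $y\in B_\infty$ such that $y^*y=(x-2\varepsilon)_+$ and $yy^*$ is orthogonal to $(x-\varepsilon)_+$. Thus $y\in J$ and $y^2=0$. By the criterion of \cite{HR}, $J$ is separably stable, as in \cite[Lemma 6.11]{CGSTW}. Also $B_\infty$ is separably $\cZ$-stable. Hence there are arbitrarily large separable unital $\cZ$-stable subalgebras $E\subset M_2(B_\infty)$ such that $I=E\cap M_2(J)$ is stable and finitely many given full homomorphisms remain full in $E$, cf.\ \cite[Lemma 7.8]{CGSTW}. We apply (F3) to such $I$, using that $E$ is the pullback of $M(I)$ and $E/I$. The forced unitization of $\psi\oplus0$ is full.

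Suppose that $\varphi$ agrees with $\psi$ at $o$ and on limit traces. Then $\varphi$ is full by (F1). By (F2), $\Ad z\circ\varphi=\psi$ modulo $J_B$ for some $z\in U(B_\infty)$, and $z(o)=e^{ih}$ modulo $J_A$ for a self-adjoint $h$ which commutes with $\psi_o(C)$ modulo $J_A$. Multiply the coordinates of $h$ by scalar bump functions at $o$ with sufficiently small supports. This extends $h$ to an element of $B_\infty$ which commutes with $\psi(C)$ modulo $J_B$. Replacing $z$ by $e^{-ih}z$, and then dividing by its value at $o$, we make $z$ based. So we may assume that $\varphi=\psi$ modulo $J$, and $[\varphi,\psi]\in KK(C,J)$ is defined. We claim:
\begin{equation}\label{star}
\mbox{if $[\varphi,\psi]=0$, then $\varphi$ and $\psi$ are conjugate by a based unitary.}
\end{equation}
Indeed, there are unital homomorphisms $E\otimes\cZ\to E$ which map $I\otimes\cZ$ into $I$ and send $x\otimes1$ to $x$ in the limit. So (F3) and a diagonal argument give a based unitary in $M_2(B_\infty)$ which conjugates $\psi\oplus0$ to $\varphi\oplus0$. It commutes with $1\oplus0$, and we take its first corner.

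Next we compute $K_*(J)$. Since $Y$ is contractible, each projection over $B_\infty$ is conjugate to its value at $o$ by a based unitary. Thus $K_0(B_\infty^0)=0$. By (F2), $K_1(Q)=0$ and $K_0(Q)=\ell^\infty(V)/c_0(V)$. Hence $K_0(J)=0$, and
\[0\to\ell^\infty(V)/c_0(V)\to K_1(J)\to K_1(B_\infty^0)\to0\]
is exact. The map $\Delta$ vanishes on exponentials of self-adjoint matrices over $J$, so it induces $\Delta:K_1(J)\to\tV$. By the formula for the exponential map, this is the inclusion on $\ell^\infty(V)/c_0(V)$. We shall show that the induced map $K_1(B_\infty^0)\to\prod V/\ell^\infty(V)$ is bijective. Sequences of exponentials show that it is surjective.

For injectivity, first consider a single based $u\in U(B)$ with $\Delta u=0$. Let $c$ be a Haar unitary in a unital copy of $\cZ$ in $A_\infty\cap A'$. The homomorphisms $\varphi,\psi$ of $C(\T)$ given by $uc$ and $c$ agree at $o$ and on traces, and $\psi$ is full. After the conjugation above, their class in $KK(C(\T),J)=K_1(J)$ has image $[u]=0$ in $K_1(B_\infty)$ and determinant $\Delta u=0$. So this class is $0$. By (\ref{star}), $u=zcz^*c^*$, and hence $u$ is within distance $1$ of a single commutator in $U(B)$. The same holds over $M_k(A)$. Now let $u_n\in U(M_k(B))$ be based, with $(\Delta u_n)_n$ bounded. After multiplying by the exponential of a bounded sequence, we may assume $\Delta u_n=0$. Then $(u_n)_n$ is within distance $1$ of a commutator, so its $K_1$-class is $0$. This proves injectivity.

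Thus $\Delta:K_1(J)\to\tV$ is an isomorphism onto a divisible group. The UCT gives $KK(C,J)=\Hom(K_1(C),\tV)$, and $[\varphi,\psi]$ corresponds to $\Delta\varphi-\Delta\psi$. Now (i) follows from (\ref{star}). For (ii), (F3) gives $\varphi:C\to M_2(B_\infty)$ which equals $\psi\oplus0$ modulo $M_2(J)$, with $[\varphi,\psi\oplus0]=\lambda$. After conjugation by a based unitary we have $\varphi(1)=1\oplus0$.

For (iii), let $\iota$ denote the constant inclusion of $A$. By (F2) there is a unital homomorphism $A\to B^\infty$ with the required traces, whose value at $o$ is $\iota$. Since $B_\infty/J$ is the pullback of $B^\infty$ and $A_\infty$ over $A^\infty$, we obtain $\bar\varphi:A\to B_\infty/J$ which equals $\iota$ modulo $Q$. The class $[\bar\varphi,\iota]\in KK(A,Q)=\Hom(K_0(A),K_0(Q))$ vanishes by the hypothesis on $\theta_t$. So $\bar\varphi$ has the same $KK$-class as the liftable map $\iota$, and the extension it defines has trivial Ext class. As $A$ is simple, (F3) lifts $\bar\varphi\oplus0$ to $M_2(B_\infty)$. Correct the unit as in (ii).
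\end{proof}

Let $\cG(A)$ be the set of pairs $(\theta,\delta)$, where $\theta$ is a unital order automorphism of $\Aff(A)$ and $\delta:U_\infty(A)\to\Aff(A)$ is a homomorphism such that
\[\delta(e^{2\pi ih})=\theta(\hat h)-\hat h,\qquad h\in M_k(A)_{\rm sa},\ k\in\N.\]
Such a $\delta$ is continuous on each $U(M_k(A))$, and $\theta$ fixes the image of $K_0(A)$. The product $(\theta,\delta)(\theta',\delta')=(\theta\theta',\delta+\theta\delta')$ makes $\cG(A)$ a group. We give it the topology of pointwise convergence. A continuous path $\sigma$ in $\Aut(A)$ with $\sigma_0=\id$ defines a continuous path
\[I(\sigma)_t=(\hat\sigma_t,\delta^\sigma_t)\in\cG(A),\qquad\delta_t^\sigma(u)=\Delta\big((\sigma_s(u))_{0\le s\le t}\big).\]
The element $I(\sigma)_t$ depends only on the homotopy class of $\sigma|_{[0,t]}$. It follows that $I(\sigma\sigma')=I(\sigma)I(\sigma')$ for pointwise products. Also $I(\Ad u)=1$ for unitary paths $u$ with $u_0=1$.

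\begin{lemma}\label{paths}
\begin{itemize}
\item[\rm(i)] Suppose that $I(\sigma)=I(\sigma')$ on $[0,T]$. For a compact $K\subset A$ and $\eta>0$ there is a unitary path $u$ with $u_0=1$ and $\|\Ad u_t\circ\sigma_t(a)-\sigma'_t(a)\|<\eta$ for $a\in K$, $t\in[0,T]$.
\item[\rm(ii)] Every continuous path $\gamma:[0,T]\to\cG(A)$ with $\gamma_0=1$ is of the form $I(\sigma)$.
\end{itemize}
\end{lemma}
\begin{proof}
Take $Y=[0,T]$. Part (i) is Lemma \ref{fam} (i) with $C=A$.

For (ii), write $\gamma_t=(\theta_t,\delta_t)$. Lemma \ref{fam} (iii) and (ii) give $\varphi:A\to B_\infty$ with $\varphi_o=\iota$, traces $\theta_t$, and $\Delta\varphi=\delta$. These data are constant sequences. So, by Lemma \ref{fam} (i), $\varphi$ is unitarily equivalent to its reindexing along any map $\N\to\N$ which tends to infinity. By \cite[Theorem 4.3]{Gab}, a homomorphism with this property is unitarily equivalent to a constant one $\Phi:A\to B$. Thus $\Phi_0$ is approximately inner, and $(\Phi_t)$ has traces $\theta_t$ and determinants $\delta_t$.

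Obtain $\Psi$ in the same way from $\gamma_t^{-1}=(\theta'_t,\delta'_t)$. The path $\Psi_t\Phi_t$ acts trivially on traces, and its determinant at $u$ is $\delta'_t(\Phi_0(u))+\theta'_t\delta_t(u)=0$. The same holds for $\Phi_t\Psi_t$. Extend $\Phi$ and $\Psi$ to $C(Y)$-linear endomorphisms of $B$. By Lemma \ref{fam} (i), applied after conjugating by a unitary of $A_\infty$, both composites are approximately inner. Elliott's intertwining gives an automorphism of $B$ which is approximately unitarily equivalent to $\Phi$. It fixes $C(Y)$, so it is a continuous path $\sigma'_t$ in $\Aut(A)$. Take $\sigma_t=\sigma'_t\circ(\sigma'_0)^{-1}$.
\end{proof}

Let $W$ be a compact metrizable space. A sequence of continuous maps $u_n:W\to U(A)$ is {\it central} if $\max_w\|[u_n(w),a]\|\to0$ for all $a\in A$. We disregard finitely many terms when convenient. For a projection $p\in M_k(A)$, let $u_n[p]$ be the unitary part of $p(u_n\otimes1_k)p+1-p$. If $W$ is a cone and $u_n(o)=1$, then $[p]\mapsto(\Delta u_n[p])_n$ is a homomorphism $\Delta^u:K_0(A)\to\tV$, and it is additive in $u$.

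We call a sequence on $W$ {\it neutral} if it extends to a central sequence $u$ on the cone over $W$ with $u_n(o)=1$ and $\Delta^u=0$. This notion has the following properties.
\begin{itemize}
\item[(N1)] Products and adjoints of neutral sequences are neutral. So are their compositions with a continuous map $W'\to W$.
\item[(N2)] If $u$ is neutral, $\alpha$ is a flow, and $f\in C(W,\R)$, then $w\mapsto\alpha_{f(w)}(u_n(w))$ is neutral.
\item[(N3)] If $u$ is neutral, the determinants of $u_n[p]$ tend to $0$ uniformly over all paths in $W$. Conversely, a central sequence on $W\times[0,1]$ with $u_n(w,0)=1$ is neutral if, for each $p$, this holds over the paths $\{w\}\times[0,r]$.
\end{itemize}
Here (N1) is clear. For (N2), apply $\alpha_{f(w)}$ along the whole ray through $w$. Write $\alpha_{-s}(p)=z_spz_s^*$ with $z_s$ a continuous unitary path. Then $u_n[\alpha_{-s}(p)]-z_su_n[p]z_s^*\to0$ uniformly for bounded $s$, which gives the assertion. The first part of (N3) holds because cones are simply connected. For the converse, contract the second variable.

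\begin{lemma}\label{hom}
\begin{itemize}
\item[\rm(i)] Let $u$ be neutral on $W\times[0,T]$ with $u_n(w,0)=1$. Then there is a neutral sequence $P$ on $W\times[0,T]\times[0,1]$ such that
\begin{gather*}
P_n(w,r,0)=P_n(w,0,t)=1,\qquad P_n(w,r,1)=u_n(w,r),\\
\|P_n(w,r,t)-P_n(w,r,t')\|\le7|t-t'|.
\end{gather*}
\item[\rm(ii)] For a cone $Y$, every $\lambda\in\Hom(K_0(A),\tV)$ equals $\Delta^u$ for a central sequence $u$ on $Y$ with $u_n(o)=1$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Let $Y$ be the cone obtained by collapsing $W\times\{0\}$. Then $u\in U(B_\infty\cap A')$, and $\Delta^u=0$ by (N3). Each $u_n(Y)$ is compact, so $A_\infty$ contains a unital copy of $\cZ$ which commutes with $A$ and $u$. Take a self-adjoint $h$ in this copy whose spectral measure is uniform on $[-\pi,\pi]$, and put $c=e^{ih}$. Define $\varphi,\psi:A\otimes C(\T)\to B_\infty$ by $\varphi(a\otimes f)=af(uc)$ and $\psi(a\otimes f)=af(c)$.

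The map $\psi$ is full, since it factors injectively through $A\otimes\cZ$. The two maps agree at $o$. They agree on traces, since $\tau(au^kc^k)=\tau(au^k)\tau_\cZ(c^k)=0$ for $k\ne0$. On $K_1(A\otimes C(\T))=K_1(A)\oplus K_0(A)$ we have $\Delta\varphi-\Delta\psi=(0,\Delta^u)=0$. Lemma \ref{fam} (i) gives $z\in U(B_\infty\cap A')$ with $z(o)=1$ and $u=zcz^*c^*$.

Choose unitary lifts $z_n$ with $z_n(o)=1$ and self-adjoint lifts $h_n\in A$ with $\|h_n\|\le\pi$. Then $u_n=z_ne^{ih_n}z_n^*e^{-ih_n}e^{ik_n}$, where $k_n\in B_{\rm sa}$, $k_n(o)=0$, and $\|k_n\|\to0$. Put
\[P_n(\,\cdot\,,t)=z_ne^{ith_n}z_n^*e^{-ith_n}e^{itk_n}.\]
This is central, and its Lipschitz constant in $t$ is at most $2\pi+\|k_n\|$. The determinant of $P_n[p]$ along $[0,t]$ is uniformly asymptotic to $t/2\pi$ times the trace of $p(z_nh_nz_n^*-h_n)p$. This tends to $0$ because $z$ commutes with $p$. So $P$ is neutral by (N3).

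(ii) Define $\psi$ as above, using any unital copy of $\cZ$ in $A_\infty\cap A'$. Lemma \ref{fam} (ii) gives $\varphi$ with $\Delta\varphi-\Delta\psi=(0,\lambda)$. By Lemma \ref{fam} (i) we may assume that $\varphi|_A$ is the inclusion. Take $u=\varphi(1\otimes\id_\T)c^*$.
\end{proof}

\section{Cocycle conjugacy of flows}\label{S4}
Let $\theta$ be a pointwise continuous one-parameter group of unital order automorphisms of $\Aff(A)$. Let $H^1_\theta(\R,\Aff(A))$ be the space of continuous maps $f:\R\to\Aff(A)$ with $f_{s+t}=f_s+\theta_s(f_t)$, modulo the maps $t\mapsto\theta_t(g)-g$. For a flow $\alpha$, the path $I(\alpha)$ is a one-parameter subgroup of $\cG(A)$, and it is unchanged by cocycle perturbations. We define the {\it rotation map} by
\[R_\alpha:K_1(A)\to H^1_{\hat\alpha}(\R,\Aff(A)),\qquad R_\alpha([u])=[\,t\mapsto\delta^\alpha_t(u)\,].\]
If $A$ has a unique tracial state $\tau$, the target is $\R$ and $R_\alpha([u])=\frac1{2\pi i}\frac d{dt}\big|_{t=0}\tau(\alpha_t(u)u^*)$ for smooth $u$.

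\begin{theorem}\label{main}
Let $A$ and $A'$ be classifiable C$^*$-algebras.
\begin{itemize}
\item[\rm(i)] Let $\alpha$ and $\beta$ be flows of finite Rohlin dimension on $A$ and $A'$. They are cocycle conjugate if and only if some isomorphism between the Elliott invariants of $A$ and $A'$ carries $(\hat\alpha,R_\alpha)$ to $(\hat\beta,R_\beta)$. Every such isomorphism is induced by a cocycle conjugacy.
\item[\rm(ii)] Suppose that $\theta$ is as above and fixes the image of $K_0(A)$ pointwise. Let $R:K_1(A)\to H^1_\theta(\R,\Aff(A))$ be any homomorphism. Then there is a flow $\alpha$ on $A$ of Rohlin dimension at most one with $(\hat\alpha,R_\alpha)=(\theta,R)$.
\end{itemize}
\end{theorem}

Fix $T>0$. On $X=S^3=\{(z_0,z_1)\in\mathbb C^2:|z_0|^2+|z_1|^2=1\}$ we consider the flow $x+t:=e^{-2\pi it/T}x$. If $z_j(x)\neq0$, define $s_j(x)\in[0,T)$ by $z_j(x-s_j(x))>0$. Let $r_j:X\to[0,T]$ be a continuous function of $|z_j|$ which is $0$ for $|z_j|\le1/2$ and $T$ for $|z_j|\ge2/3$. On each orbit $r_0=T$ or $r_1=T$. The first lemma turns an arbitrary path into an exact cocycle over $X$.

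\begin{lemma}\label{cut}
Let $G$ be a topological group and $g:[0,T]\to G$ a continuous path. There is a continuous map $c:\R\times X\to G$ with $c(s+t,x)=c(s,x)c(t,x-s)$ and the following property. For each $x$ there is a path $t\mapsto(a_1,b_1,\dots,a_4,b_4)\in[0,T]^8$, $0\le t\le T$, such that
\[c(t,x)=g(b_4)g(a_4)^{-1}\cdots g(b_1)g(a_1)^{-1},\qquad a_i\le b_i,\qquad\textstyle\sum_i(b_i-a_i)=t.\]
\end{lemma}
\begin{proof}
Put $s(x)=s_0(x)$ if $r_0(x)>0$ and $s_0(x)<r_0(x)$, and $s(x)=s_1(x)$ otherwise. Call $x$ a cut point if $s_0(x)\in\{0,r_0(x)\}$ or $s_1(x)=0$. Each orbit has at most three cut points. The function $s:X\to[0,T]$ is continuous at all other points, and it increases at unit speed between cut points.

For $t\ge0$, divide the orbit segment from $x-t$ to $x$ at the cut points. To a piece on which $s$ runs from $a$ to $b$ assign $g(b)g(a)^{-1}$. Let $c(t,x)$ be the product of these elements, with later pieces on the left. Further subdivision does not change the product. This gives the cocycle identity, if we set $c(-t,x)=c(t,x+t)^{-1}$. A segment of length $T$ has at most four pieces, which gives the stated form.

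Suppose that $(t_n,x_n)\to(t,x)$ with $t_n\ge0$. Along a subsequence the number of pieces is constant, and their endpoints and the numbers $a,b$ converge. Pieces whose length tends to $0$ contribute $1$ in the limit. On every other limit piece, $s$ runs from $\lim a$ to $\lim b$, by its continuity off the cut points. Hence $c(t_n,x_n)\to c(t,x)$ along this subsequence, and $c$ is continuous.
\end{proof}

The next lemma replaces Kishimoto's cohomology vanishing \cite{Kis} and Szab\'o's approximation by cocycle perturbations \cite{Sz}, both of which use the Rohlin property.

\begin{lemma}\label{local}
Let $\alpha$ be a flow of finite Rohlin dimension on a classifiable $A$.
\begin{itemize}
\item[\rm(i)] Every flow $\beta$ with $I(\beta)=I(\alpha)$ is a limit of cocycle perturbations of $\alpha$.
\item[\rm(ii)] For $\varepsilon>0$ and a finite $E\subset A$ there is a neighbourhood $\cV$ of $\alpha$ with the following property. If $\beta\in\cV$ and $I(\beta)=I(\alpha)$, then for every finite $E'\subset A$ and $\eta>0$ there are an $\alpha$-cocycle $w$ and $v\in U(A)$ such that, for $0\le t\le1$,
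\begin{gather*}
\|\Ad w_t\circ\alpha_t(a)-\beta_t(a)\|<\eta\quad(a\in E'),\\
\|v^*w_t\alpha_t(v)-1\|<\varepsilon,\qquad\|[v,a]\|<\varepsilon\quad(a\in E).
\end{gather*}
\end{itemize}
\end{lemma}
\begin{proof}
Suppose that (ii) fails. Then there are flows $\beta^{(n)}\to\alpha$ with $I(\beta^{(n)})=I(\alpha)$ for which the conclusion fails for some $E'_n$ and $\eta_n$. We may assume that the $E_n'$ increase to a dense set and that $\eta_n\to0$. Fix $T\ge1$ with $14/T<\varepsilon$.

{\it Step 1: a neutral path.}
Put $K_n=\{\beta^{(n)}_t(a):|t|\le T,\ a\in E'_n\}$. By Lemma \ref{paths} (i) there are unitary paths $u_n$ on $[0,T]$ with $u_n(0)=1$ and
\begin{equation}\label{approx}\|\Ad u_n(s)\circ\alpha_s(a)-\beta_s^{(n)}(a)\|<\eta_n/10,\qquad a\in K_n,\ s\in[0,T].
\end{equation}
As $\beta^{(n)}\to\alpha$, the sequence $u$ is central. Using a linear section of $\prod V\to\tV$, lift $\Delta^u$ to homomorphisms $\lambda_n:K_0(A)\to V$. For each $n$, apply Lemma \ref{hom} (ii) to the constant sequence $-\lambda_n$, and let $e_n$ be a far coordinate of the result. If the coordinates are far enough, then $e$ is central, $\Delta^e=-\Delta^u$, and $u_ne_n$ still satisfies (\ref{approx}). So we may assume that $u$ is neutral.

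{\it Step 2: a neutral cocycle over $X$.}
Apply Lemma \ref{cut} to $G=U(A)\rtimes_\alpha\R$ and $g(s)=(u_n(s),s)$. The first component of the resulting map is a continuous $c_n:\R\times X\to U(A)$ with
\[c_n(s+t,x)=c_n(s,x)\,\alpha_s(c_n(t,x-s)).\]
Each of the eight factors $g(b_i)$, $g(a_i)^{-1}$ contributes an error less than $\eta_n/10$ by (\ref{approx}). Hence
\begin{equation}\label{approx2}
\|\Ad c_n(t,x)\circ\alpha_t(a)-\beta^{(n)}_t(a)\|<\eta_n,\qquad a\in E_n',\ t\in[0,T],\ x\in X.
\end{equation}
By (N1) and (N2), the first components of $g(b_4)g(a_4)^{-1}\cdots g(b_1)g(a_1)^{-1}$ form a neutral sequence on $[0,T]^8$. Each path $t\mapsto c_n(t,x)$ is its composition with a path in this cube. By (N3), the sequence $(c_n)$ is neutral on $[0,T]\times X$.

{\it Step 3: straightening.}
We omit the index $n$. For a continuous $v:X\to U(A)$ put
\[c^v(t,x)=v(x)^*c(t,x)\alpha_t(v(x-t)).\]
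Define the {\it speed} of $v$ on an orbit as the least $L\in[0,\infty]$ such that $\|c^v(t,x)-1\|\le Lt$ for all $t>0$ and all $x$ in the orbit. Let $W_j=\{y\in X:z_j(y)\in[1/3,1]\}$. On $W_j\times[0,T]$ put
\[\xi(y,s)=\alpha_{-s}\big(c(s,y+s)^*v(y+s)\big).\]
For $s\le s'$ the cocycle identity gives $\xi(y,s')^*\xi(y,s)=\alpha_{-s'}(c^v(s'-s,y+s'))$. So the speed on the orbit of $y$ is the Lipschitz constant of $\xi(y,\cdot)$.

Suppose that $v$ is a neutral sequence. Then so is $\xi$. Take $P$ from Lemma \ref{hom} (i) for $\xi(y,0)^*\xi(y,r)$. For $r,s\in[0,T]$ define
\[\zeta(y,r,s)=\xi(y,0)\,P(y,r,s/T)\,\xi(y,r)^*\,\xi\big(y,r+s(T-r)/T\big).\]
This sequence is neutral. It equals $\xi(y,s)$ if $r=0$, $s=0$, or $s=T$. Its Lipschitz constant in $s$ exceeds that of $\xi(y,\cdot)$ by at most $7/T$. For $r=T$ the last two factors cancel, so the constant is then at most $7/T$. For $\mu\in[0,1]$ put
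\[v^\mu(y+s)=c(s,y+s)\,\alpha_s\big(\zeta(y,\mu r_j(y),s)\big),\qquad y\in W_j,\ s\in[0,T],\]
and put $v^\mu=v$ on the remaining orbits. The boundary values of $\zeta$ show that this is well defined and continuous on $X\times[0,1]$, and that $v^0=v$. Moreover
\[(v^*v^\mu)(y+s)=\alpha_s\big(\xi(y,s)^*\zeta(y,\mu r_j(y),s)\big),\]
and the right side is neutral on $W_j\times[0,T]\times[0,1]$. By (N3), $v^*v^\mu$ is neutral on $X\times[0,1]$. Therefore $v^1$ is neutral.

The passage from $v$ to $v^1$ raises the speed on any orbit by at most $7/T$, and makes it at most $7/T$ where $r_j=T$. Start from $v=1$ and do this for $j=0$ and then for $j=1$. We obtain a central sequence $v_n:X\to U(A)$ whose speed is at most $14/T<\varepsilon$ on every orbit.

{\it Step 4: return to $A$.}
Fix $n$ so large that $v_n$ is defined and commutes with $E$ to within less than $\varepsilon$. Then $c=c_n$ is a cocycle for the flow $\tilde\alpha_t(f)(x)=\alpha_t(f(x-t))$ on $C(X,A)$. By (\ref{approx2}) and Step 3, the pair $(c,v_n)$ satisfies the three required inequalities in $C(X,A)$. Theorem \ref{towers} (iii), for $p=2\pi/T$, gives an equivariant homomorphism $\Theta:C(X,A)\to A_{\infty,\alpha}$ which is the identity on $A$.

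Let $b$ be the unitary part of $\int f(t)c_t\,dt$, where $f$ is a smooth probability density with small support near $0$. Then $b^*c_t\tilde\alpha_t(b)$ is a differentiable cocycle. Let $ih$ be its derivative at $0$. Lift $\Theta(h)$ to self-adjoint elements $h_l\in A$, and lift $\Theta(b)$ and $\Theta(v_n)$ to unitaries $b_l$ and $v'_l$. Let $w^l$ be the $\alpha$-cocycle with derivative $ih_l$ at $0$. By the Dyson series, the $\alpha$-cocycles $b_lw^l_t\alpha_t(b_l^*)$ are equicontinuous and represent $\Theta(c_t)$. For large $l$, this cocycle and $v'_l$ satisfy the three inequalities on $[0,1]$. This contradiction proves (ii).

For (i), use only (\ref{approx}), (\ref{approx2}), and Step 4. These do not need centrality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(i) Necessity was noted above. For the converse, every isomorphism of the Elliott invariants lifts to an isomorphism $A\to A'$ by the classification theorem (see \cite{CGSTW}). So assume that $A'=A$, $\hat\alpha=\hat\beta=\theta$, and $R_\alpha=R_\beta$. Using a linear section of the coboundary map, we find a homomorphism $f:K_1(A)\to\Aff(A)$ with
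\[\delta^\alpha_t(u)-\delta^\beta_t(u)=f([u])-\theta_t(f([u])).\]
Lemma \ref{paths} (ii) gives a path $\sigma$ with $I(\sigma)_s=(\id,sf)$ for $s\in[0,1]$. The automorphism $\sigma_1$ acts trivially on the Elliott invariant, and
\[I(\sigma_1\beta\sigma_1^{-1})_t=(\id,f)\,I(\beta)_t\,(\id,-f)=I(\alpha)_t.\]
So we may assume that $I(\alpha)=I(\beta)$. We show by the Evans--Kishimoto argument that $\alpha$ and $\beta$ are then cocycle conjugate through an approximately inner automorphism. Note that cocycle perturbations have the same action on central sequences, and hence the same Rohlin dimension.

Let $E_n$, $n\ge0$, be increasing finite sets with dense union in $A$. We construct flows $\alpha^{(n)}$ and inner automorphisms $\rho_n$. Once $\alpha^{(n)}$ and $\rho_n$ are known, let $\cV_n$ be the neighbourhood which Lemma \ref{local} (ii) gives for $\alpha^{(n)}$, $2^{-n}$, and $E_n\cup\rho_n(E_n)$. Put $\alpha^{(0)}=\alpha$ and $\rho_0=\rho_1=\id$. By Lemma \ref{local} (i), choose a cocycle perturbation $\alpha^{(1)}\in\cV_0$ of $\beta$.

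Suppose that $\alpha^{(n+1)}\in\cV_n$ and $\rho_{n+1}$ have been constructed. Lemma \ref{local} (ii) gives an $\alpha^{(n)}$-cocycle $w^n$ and $v_n\in U(A)$ such that $\alpha^{(n+2)}:=\Ad w^n\circ\alpha^{(n)}$ lies in $\cV_{n+1}$ and, for $0\le t\le1$,
\begin{gather*}
\|\alpha_t^{(n+2)}(a)-\alpha_t^{(n+1)}(a)\|<2^{-n}\quad(a\in E_n),\\
\|v_n^*w^n_t\alpha_t^{(n)}(v_n)-1\|<2^{-n},\qquad\|[v_n,a]\|<2^{-n}\quad(a\in E_n\cup\rho_n(E_n)).
\end{gather*}
Put $\rho_{n+2}=\Ad v_n\circ\rho_n$. Define $U^0=U^1=1$ and $U_t^{n+2}=\rho_n^{-1}\big(v_n^*w_t^n\alpha_t^{(n)}(v_n)\big)U^n_t$. Let $i\in\{0,1\}$ be the parity of $n$. By induction, $U^n$ is an $\alpha^{(i)}$-cocycle and
\[\alpha^{(n)}_t=\rho_n\circ\Ad U^n_t\circ\alpha_t^{(i)}\circ\rho_n^{-1}.\]
Along each parity, the commutator estimates show that $\rho_n$ and $\rho_n^{-1}$ converge pointwise. Call the limit automorphism $\bar\rho_i$. The cocycles $U^n$ converge uniformly on $[0,1]$, and so on compact sets, to an $\alpha^{(i)}$-cocycle $\bar U^i$. The first estimate gives
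\[\bar\rho_0\circ\Ad\bar U^0_t\circ\alpha_t\circ\bar\rho_0^{-1}=\bar\rho_1\circ\Ad\bar U^1_t\circ\alpha^{(1)}_t\circ\bar\rho_1^{-1}.\]
This proves (i).

(ii) The determinant defines a homomorphism $\ell$ from the identity component of $U_\infty(A)$ to $\Aff(A)/\Aff(A)^\theta$. It vanishes on the commutator subgroup of $U_\infty(A)$. Since the target is divisible, $\ell$ extends to $U_\infty(A)$. Lift $R$ to a homomorphism $\tilde R$ into the vector space of cocycles, and put
\[\delta_t(u)=(\theta_t-\id)\ell(u)+\tilde R([u])_t.\]
Then $\gamma_t=(\theta_t,\delta_t)$ is a continuous one-parameter subgroup of $\cG(A)$, and it suffices to realize $\gamma$. Lemma \ref{paths} (ii) gives a path $\sigma$ with $I(\sigma)=\gamma$ on $[0,1]$. Setting $\sigma_{t+k}=\sigma_t\sigma_1^k$ for $k\in\N$, we have $I(\sigma)=\gamma$ on $[0,\infty)$.

Fix a unital embedding $C(X)\subset\cZ$ on which $\tau_\cZ$ is the rotation invariant probability measure; it exists by \cite[Corollary C]{CGSTW}. Put
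\[D_n=A\otimes\cZ^{\otimes n}\subset C_n=C(X,D_n)\subset D_{n+1}.\]
We identify the traces and $K$-groups of $D_n$ with those of $A$. Let $(T_n)$ take each positive rational value infinitely often. We shall choose unitary paths $u^n$ in $D_n$ with $u^n_0=1$, starting with $u^1=1$. Given $u^n$, apply Lemma \ref{cut} with $T=T_n$, $G=\Aut(D_n)$, and $g(s)=\Ad u^n_s\circ(\sigma_s\otimes\id)$. The resulting cocycle $c_n$ defines a flow on $C_n$ by
\[\alpha^{(n)}_t(f)(x)=c_n(t,x)\big(f(x-t)\big).\]
The invariant $I$ is multiplicative and homotopy invariant, and $\gamma$ is a one-parameter group. So the formula in Lemma \ref{cut} shows that each path $t\mapsto c_n(t,x)$ acts on traces by $\theta_t$ and has determinant $\delta_t$ on $U_\infty(A)$.

Compare the two paths of embeddings $\alpha_t^{(n)}$ and $(\sigma_t\otimes\id)|_{C_n}$ of $C_n$ into $D_{n+1}$, for $0\le t\le T_{n+1}$. They define full homomorphisms into $C([0,T_{n+1}],D_{n+1})$ which agree at $t=0$. They agree on traces, because the measure on $X$ is invariant. Let $S:X\to SU(2)$ be the standard identification. The group $K_1(C_n)$ is generated by $U_\infty(A)$ and by the unitaries $p\otimes S+(1-p)\otimes1_2$, with $p$ a projection over $A$. On $U_\infty(A)$ both paths have determinant $\delta_t$. On the other generators both have determinant $0$: over each point of $X$ the projection moves by unitary conjugation, and $S$ moves inside $SU(2)$.

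By Lemma \ref{fam} (i) for $D_{n+1}$, we can therefore choose $u^{n+1}$ so that $\Ad u_t^{n+1}\circ(\sigma_t\otimes\id)$ is arbitrarily close to $\alpha_t^{(n)}$ on any compact subset of $C_n$, uniformly for $t\in[0,T_{n+1}]$. For $|t|\le n$ the automorphism $c_{n+1}(t,x)$ is a product of boundedly many factors $g(s)^{\pm1}$. So, as in (\ref{approx2}), we can arrange that
\[\|\alpha_t^{(n+1)}(f)-\alpha_t^{(n)}(f)\|<2^{-n},\qquad|t|\le n,\ f\in E_n.\]
Here the $E_n\subset C_n$ are increasing finite sets whose union is dense in $A\otimes\cZ^{\otimes\infty}$, and $E_n$ contains the coordinate functions $z_0,z_1\in C_n$.

Then $\alpha_t=\lim_n\alpha^{(n)}_t$ is a flow on $A\otimes\cZ^{\otimes\infty}$. It acts on traces by $\theta_t$ and has determinant $\delta_t$ on $U_\infty(A)$. The coordinate functions in $C_n$ commute with $D_n$, and they have frequency $2\pi/T_n$ for $\alpha$ up to an error $2^{-n+1}$ on $[-n,n]$. Every $p>0$ is a limit of a subsequence of $(2\pi/T_n)$, so $\alpha$ has Rohlin dimension at most one. Finally, transport $\alpha$ to $A$ by an isomorphism $A\to A\otimes\cZ^{\otimes\infty}$ which is approximately unitarily equivalent to $a\mapsto a\otimes1$.
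\end{proof}

\begin{remark}
A unitary $u$ with $\alpha_t(u)\approx e^{ipt}u$ has rotation number close to $p/2\pi$ at every invariant trace. So if $K_1(A)$ is a torsion group, none of the flows in Theorem \ref{main} has the Rohlin property.

A flow of finite Rohlin dimension has no KMS state at a nonzero inverse temperature. Indeed, the limit state on $A_{\infty,\alpha}$ would be a KMS state, and so would vanish on $x^*x$ for every normal $x$ of nonzero frequency. By \cite{PS}, such a flow on a UHF algebra is not approximately inner. The corollary below thus shows that the failure of the Powers--Sakai conjecture, first proved in \cite{MS2}, is generic. We do not treat the problem of deducing finite Rohlin dimension from conditions on the crossed product, in the spirit of \cite{HM}.
\end{remark}

\begin{corollary}\label{cor}
Let $A$ be a classifiable C$^*$-algebra.
\begin{itemize}
\item[\rm(i)] Fix a flow $\kappa$ on $\cZ$ of finite Rohlin dimension. For arbitrary flows $\alpha,\beta$ on $A$, the flows $\alpha\otimes\kappa$ and $\beta\otimes\kappa$ are cocycle conjugate if and only if an automorphism of the Elliott invariant carries $(\hat\alpha,R_\alpha)$ to $(\hat\beta,R_\beta)$.
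\item[\rm(ii)] The flows of finite Rohlin dimension form a dense $G_\delta$ subset of the space of flows on $A$.
\item[\rm(iii)] Suppose that $A$ has a unique tracial state and $K_1(A)$ is a torsion group, as is the case for $\cZ$ and for UHF algebras. Then $A$ has exactly one flow of finite Rohlin dimension up to cocycle conjugacy, and its class is comeagre.
\end{itemize}
\end{corollary}
\begin{proof}
The flow $\kappa$ exists by Theorem \ref{main} (ii). Its towers serve as towers for $\alpha\otimes\kappa$, and $\alpha\otimes\kappa$ has the same invariant as $\alpha$. This gives (i).

By Theorem \ref{towers}, a flow has finite Rohlin dimension if and only if the relations in Theorem \ref{towers} (iii) can be satisfied in $A$ to within $1/k$ for $0\le t\le1$, for all $k\in\N$, all rational $p>0$, and all finite subsets of a countable dense set. These are countably many open conditions. Take isomorphisms $\varphi_n:A\otimes\cZ\to A$ with $\varphi_n(a\otimes1)\to a$. Then $\varphi_n\circ(\alpha\otimes\kappa)\circ\varphi_n^{-1}\to\alpha$ for every flow $\alpha$. This proves (ii).

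In (iii) the invariant takes only one value, so the assertion follows from Theorem \ref{main} and (ii).
\end{proof}

\end{document}
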